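# Optimal embeddings of partial Steiner systems and partial orthogonal Latin squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve several classical embedding problems for large orders. Every partial Steiner system $S(2,k,n)$ embeds in an $S(2,k,v)$ for every large admissible $v\ge (k-1)n+1$. This extends Lindner's conjecture and the Doyen–Wilson theorem to all block sizes. Any $s$ mutually orthogonal partial Latin squares of order $n$ embed in $s$ mutually orthogonal Latin squares of every large order $v\ge(s+1)n$. For large $n$, this answers a question asked by Evans in 1960. Every Steiner quadruple system of order $n$ embeds in one of every large admissible order $v\ge 2n$. All three bounds are best possible. For partial Steiner systems of arbitrary strength $t$, the optimal bound is $(k-t+1+o(1))n$.

## 1. Introduction

How many points must be added to complete a partial design? De Vas Gunasekara and Horsley [4] found optimal bounds for partial decompositions of complete graphs into stars. We treat the original setting of this question, in which the blocks are cliques.

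A *partial $S(t,k,n)$* is a family of $k$-subsets (*blocks*) of an $n$-set such that every $t$-subset lies in at most one block. The uncovered $t$-sets form its *leave*. If the leave is empty, the family is a *Steiner system* $S(t,k,n)$. An order $v$ is *admissible* if $\binom{k-i}{t-i}$ divides $\binom{v-i}{t-i}$ for $0\le i<t$. An *embedding* adds points and blocks to obtain a Steiner system.

As in [5, 6], partial Latin squares are *mutually orthogonal* if they have the same filled cells and superimposing any two of them repeats no ordered pair. Complete mutually orthogonal Latin squares are called MOLS.

There is a well-known obstruction to small embeddings. Suppose an $S(t,k,v)$ has a subsystem of order $n<v$. Take $t-2$ points of the subsystem and one point outside it. The $(v-t+1)/(k-t+1)$ blocks through these points each contain at most one further point of the subsystem, and together they contain all such points. Hence

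$$v\ge (k-t+1)(n-t+2)+t-1. \tag{1}$$

Similarly, if $s$ MOLS of order $n$ embed in order $v>n$, then $v\ge(s+1)n$.

### Previous results

**Strength two.** Here (1) reads $v\ge(k-1)n+1$. For $k=3$, Doyen and Wilson [7] showed that this bound suffices for complete systems. Bryant and Horsley [3] proved Lindner's conjecture that it suffices for partial systems. For complete systems, the case $k=4$ is also known [21], and Dukes, Lamken and Ling [10] handled general $k$ when $v>(k-1+\varepsilon)n$ and $n$ is large.

For partial systems with $k\ge4$, minimum degree decomposition theorems give linear bounds, for example $(100k+o(1))n$ from [13, 19]. This approach cannot go below $(k+1-o(1))n$, because the minimum degree threshold is at least $k/(k+1)$ (see [13]). Nenadov, Sudakov and Wagner [20] obtained the bound $n+7k^2\sqrt b$ for systems with $b\le\varepsilon n^2$ blocks.

**Latin squares.** Evans [12] proved that a partial Latin square of order $n$ embeds in every order $v\ge2n$, and asked for the corresponding bound for orthogonal pairs. Donovan and Yazıcı [6] gave embeddings of order $O(n^4)$. The results of [2] give a linear bound with a very large constant; see the survey [5]. For complete squares, the sharp bound is known for $s=2$ [15], and results for general $s$ with larger constants appear in [8, 9].

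**Higher strength.** Keevash's theorem [16] gives a linear bound with an unspecified constant. For complete quadruple systems $S(3,4,n)$, where (1) reads $v\ge2n$, Granville and Hartman [14] showed that $v\ge12.54n$ suffices for large $n$.

### New results

**Theorem 1.** *For every $k\ge3$ there is $v_0$ such that every partial $S(2,k,n)$ embeds in an $S(2,k,v)$ for every admissible $v\ge\max\{(k-1)n+1,\,v_0\}$.*

**Theorem 2.** *For every $s\ge1$ there is $v_0$ such that any $s$ mutually orthogonal partial Latin squares of order $n$ embed in $s$ MOLS of order $v$ for every $v\ge\max\{(s+1)n,\,v_0\}$.*

**Theorem 3.** *For all $k>t\ge2$ there are $\delta>0$ and $v_0$ such that every partial $S(t,k,n)$ embeds in an $S(t,k,v)$ for every admissible*
$$v\ge\max\{(k-t+1)n+n^{1-\delta},\,v_0\}.$$
*For every large $n$, some partial $S(t,k,n)$ has no embedding of order less than $(k-t+1)n-O(1)$.*

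**Theorem 4.** *There is $v_0$ such that every $S(3,4,n)$ embeds in an $S(3,4,v)$ for every admissible $v\ge\max\{2n,\,v_0\}$.*

The obstructions above show that the bounds $(k-1)n+1$, $(s+1)n$ and $2n$ are best possible. In particular, the answer to Evans's question is $3n$ for all large $n$.

The main difficulty in Theorems 1 and 2 is that the extremal order leaves no slack. Every new point imposes an exact linear equation on the numbers of blocks of each type through it. We cover the leave by bounded configurations that preserve all these equations wherever they are placed. We place them by the nibble method when the leave is dense, and by an exchange argument when it is sparse. A theorem of Keevash then decomposes what remains.

## 2. Tools

Implicit constants depend only on $k$. The notation $a\ll b$ means that $a$ is sufficiently small in terms of $b$ and $k$. A $t$-graph is *$K_k^t$-divisible* if the degree of every $i$-set is divisible by $\binom{k-i}{t-i}$ for $0\le i<t$.

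**Theorem A** (a case of Keevash [16, Theorem 1.10]). *For $k>t$ there are $\varepsilon,\omega_0>0$ such that the following holds for large $v$ and $v^{-\varepsilon}<\omega<\omega_0$. Let $G$ be a $K_k^t$-divisible $t$-graph on $v$ vertices that contains every $t$-set meeting some set $Y$ with $|Y|\ge v/2$. Suppose all $k$-cliques of $G$ can be given weights in $[\omega v^{t-k},\omega^{-1}v^{t-k}]$ so that the cliques containing each edge have total weight $1$. Then $G$ decomposes into $k$-cliques.*

The extendability hypothesis of [16] holds here because the new vertices of any bounded extension can be placed anywhere in $Y$.

For the second tool, let $H$ and $G$ be $t$-graphs whose vertex sets are partitioned into corresponding parts. The *index* of a set lists the sizes of its intersections with the parts. Let $I$ be the set of indices of edges of $H$. Let $\Gamma$ consist of all $t$-subsets of $V(G)$ with index in $I$, and suppose $G\subseteq\Gamma$.

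The *degree vector* of a set records, for each index in $I$, the number of edges of that index containing the set. Call $G$ *$H$-divisible* if the degree vector of every subset of $V(G)$ is an integer combination of degree vectors of subsets of $V(H)$ with the same index.

Given $h$ and $n$, call $G$ *$(p,\beta)$-typical* if
$$|N_G(S)\cap P|=p^{|S|}\,|N_\Gamma(S)\cap P|\pm\beta n$$
for every part $P$ and every family $S$ of at most $h$ sets of size $t-1$. Here $N_G(S)$ is the set of vertices that extend every member of $S$ to an edge of $G$.

**Theorem B** (Keevash [17, Theorem 7.8]; a case of the form stated in [18, Theorem 3.2]). *For every partitioned $H$ there is $h$ such that, for every $p\in(0,1]$, the following holds for sufficiently small $\beta>0$ and large $n$. If $G$ is $H$-divisible and $(p,\beta)$-typical, with parts of sizes between $n/2$ and $|V(H)|n$, then $G$ decomposes into copies of $H$ that respect the partition.*

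Increasing $h$ only strengthens the hypothesis. We fix $h\ge k^3$ large enough for all our applications.

Our last tool is a standard form of the nibble, going back to Alon and Yuster [1].

**Lemma 5.** *Let $\mathcal H$ be a multi-hypergraph with $n^{O(1)}$ vertices and edges, each edge having between $2$ and $O(1)$ vertices. Suppose its edges have nonnegative weights such that, uniformly, all weighted degrees are $1+o(1)$ and all weighted codegrees are $O(1/n)$. Given $n^{O(1)}$ sets of $O(n)$ vertices, there is a matching that leaves $o(n)$ vertices of each set uncovered.*

*Proof.* We use the following case of [11, Theorem 1.2]. Consider a hypergraph of fixed uniformity with degrees at most $\Delta$, codegrees at most $\Delta^{2/3}$, and edge set $E$ of size $\Delta^{O(1)}$. Given $\Delta^{O(1)}$ nonnegative functions $g$ on $E$ with $g(E)\ge\Delta^{4/3}\max g$, there is a matching $M$ with $g(M)=(1+o(1))g(E)/\Delta$ for all of them.

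Keep each edge of $\mathcal H$ independently with probability $\sqrt n$ times its weight. By Chernoff's bound, we may assume that all degrees are $(1+o(1))\sqrt n$ and all codegrees are at most $n^{1/4}$. Add private vertices to the edges to make the hypergraph simple and uniform. Apply the quoted result with $g(e)=|e\cap S|$ for each given set $S$ of size at least $\sqrt n$. Smaller sets satisfy the conclusion automatically. ∎

## 3. A common setting for Theorems 1 and 2

For Theorem 2 put $k=s+2$. By [3] and [12], we may assume $k\ge4$ in both theorems. Put $r=k-2$. We may increase $n$ by adding points that lie in no block, or by adding empty rows, empty columns and unused symbols. It therefore suffices to treat the following two settings, with $n$ large.

* **(D)** $K=K_v$, where $v=(k-1)n+\tau$ is admissible and $\tau=1$. All vertices form one *class*.
* **(T)** $K$ is complete $k$-partite with *classes* of size $v=(k-1)n+\tau$, where $0\le\tau\le k-2$.

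A *block* is a $k$-clique of $K$. In (T), the classes represent the rows, the columns and the $s$ symbol sets, and a block represents a filled cell.

Class $i$ consists of a set $X_i$ of $n$ *old* points and a set $Y_i$ of $m=rn+\tau$ *new* points. Write $X=\bigcup X_i$ and $Y=\bigcup Y_i$. We are given edge-disjoint blocks inside $X$, with leave $L\subseteq K[X]$. We must extend them to a decomposition of $K$.

In (T), first identify each $Y_i$ with $\mathbb Z_m$. For each $a\in\mathbb Z_m$ and $0\le j<\tau$, take the block whose point in $Y_i$ is $a+ij$. These blocks are edge-disjoint and cover each new point $\tau$ times. Let $G_0$ be obtained from $K$ by deleting the edges of the given blocks and, in (T), of these additional blocks. Thus $G_0[X]=L$.

### 3.1 Balance

A graph is *residual* if it is obtained from $K$ by deleting the edges of edge-disjoint blocks. In (D), its degrees are divisible by $k-1$. In (T), each of its vertices has equally many neighbours in all classes other than its own.

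Write $d(y,A)$ for the number of neighbours of $y$ in $A$. Call a graph *balanced* if every new point $y$ satisfies

$$
\begin{aligned}
d(y,Y)&=r\,d(y,X)&&\text{in (D)},\\
d(y,Y_j)&=d(y,X\setminus X_j)&&\text{in (T), for each class $j$ not containing $y$.}
\end{aligned}\tag{2}
$$

The graph $G_0$ is balanced, since $m-\tau=rn$.

A block through $y$ with $a$ old points contributes $(k-1)(1-a)$ to the left side minus the right side of (2) in (D). In (T) it contributes $1-a$. So deleting a family $\mathcal B$ of edge-disjoint blocks preserves balance provided that

$$\sum_{B\in\mathcal B:\ y\in B}\bigl(1-|B\cap X|\bigr)=0\qquad\text{for every }y\in Y. \tag{3}$$

A *spoke* is a block with exactly one old point. Deleting a spoke preserves balance.

### 3.2 Finishing a decomposition

Let $X'\subseteq X$ contain at least half of each $X_i$. Let $\Gamma(X')$ be the graph on $X'\cup Y$ formed by the edges of $K[X'\cup Y]$ that meet $Y$. Its parts are the sets $X'\cap X_i$ and $Y_i$. In Sections 3–5, typicality is measured relative to this graph.

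A *task* is a graph with at most $h$ vertices. Some of its vertices, at least one, are *roots* and are already mapped injectively into $X'\cup Y$. Every other vertex is assigned to a part. Each edge with a non-root end must have the index of an edge of $\Gamma(X')$.

**Lemma 6.** *Let $1/n\ll\beta\ll p\le1$, and let $R\subseteq\Gamma(X')$ be $(p,\beta)$-typical. Suppose that each point is the image of a root in at most $\beta n$ of a given family of tasks. Then the root maps extend to injections that respect the assigned parts and send all edges with a non-root end, over all tasks, to distinct edges of $R$. Moreover, the edges used can be taken to form a graph of maximum degree $O(\sqrt\beta\,n)$.*

*Proof.* There are $O(\beta n^2)$ tasks. Place the non-root vertices one at a time. Call a point *busy* once it has received at least $\sqrt\beta\,n$ non-root vertices, and never place a vertex on a busy point. At all times there are $O(\sqrt\beta\,n)$ busy points, and the used edges have maximum degree $O(\sqrt\beta\,n)$.

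The placed neighbours of the next vertex have at least $p^h(n/2-h)-\beta n$ common $R$-neighbours in the required part. Only $O(\sqrt\beta\,n)$ of these are busy, already occur in this task, or would reuse an edge. So a choice is always available. ∎

**Lemma 7.** *Let $1/n\ll\beta\ll p\le1$ and $|X\setminus X'|\le\beta n$. Let $G$ be a balanced residual graph whose edges form a $(p,\beta)$-typical subgraph of $\Gamma(X')$. Then $G$ decomposes into spokes.*

*Proof.* We check the divisibility hypothesis of Theorem B. It is automatic for sets of size at least two.

In (D), let $H$ be a spoke, partitioned into its old point and its new points. Every old point of $G$ has degree divisible by $k-1$. By (2), the degree vector of a new point is a multiple of $(1,r)$. Consequently $e(X,Y)=(k-1)N$ for an integer $N$, and $e(G[Y])=\binom{k-1}{2}N$. So $G$ is $H$-divisible.

In (T), the number $N_i=e(X_i,Y_j)$ is the same for all $j\ne i$, and typicality gives $N_i=pnm+O(\beta n^2)$. For each $i$, use Lemma 6 to delete $N_i-\min_lN_l$ spokes whose old points are spread evenly over $X'\cap X_i$. The resulting graph is balanced, residual and $(p,O(\sqrt\beta))$-typical, and all the $N_i$ now have a common value $N$.

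Let $H$ be the vertex-disjoint union of spokes $B_1,\dots,B_k$, where $B_i$ has its old point in class $i$.

* The degree vector of $x\in X_i$ is a multiple of that of the old point of $B_i$.
* By (2), the degree vector of $y\in Y_i$ is the sum, over $l\ne i$, of $d(y,X_l)$ times the degree vector of the class-$i$ point of $B_l$.
* We have $e(X_i,Y_j)=N$ and, by (2), $e(Y_i,Y_j)=(k-2)N$ for $i\ne j$. These are $N$ times the corresponding numbers in $H$.

So Theorem B applies in both settings. ∎

### 3.3 Gadgets

A *slot* is a placeholder for a new point of a specified class. We now allow blocks to contain slots. In (T), every block must still have one element of each class.

A *group* is a family of edge-disjoint cliques of $L$, each an edge or a triangle. A *gadget* on a group consists of:

* a *covering block* for each clique $Q$ of the group, formed by $Q$ and $k-|Q|$ slots that lie in no other covering block;
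* some *inner blocks*, each formed by $k$ of these slots.

We require that any two blocks share at most one element, and that each slot of the covering block on $Q$ lies in exactly $|Q|-1$ inner blocks. Thus (3) holds at every slot. **Deleting a copy of a gadget therefore preserves balance, wherever its slots are placed.**

**Lemma 8.** *There is a gadget on each of the following groups:*

*(a) in (D), any $\ell$ edges, where $k\le\ell<2k$ and $k\mid r\ell$;*

*(b) in (T), one edge between each pair of classes;*

*(c) in either setting, one triangle and $\binom k2-3$ further edges, provided in (T) that the group covers exactly one edge between each pair of classes.*

*Proof.* For (a), number the edges modulo $\ell$ and take slots $z_1,\dots,z_{r\ell}$. Put $z_i$ in the covering block on edge $i\bmod\ell$. Cut the sequence of slots into consecutive runs of length $k$, and let these be the inner blocks.

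For (b), and for (c) in (T), form a bipartite multigraph between covering blocks and classes. Represent a slot of class $i$ in the block on $Q$ by $|Q|-1$ edges between that block and $i$. In (b), every class has degree $\binom{k-1}2$ and every block has degree $k-2$. In (c), every class has degree $\binom{k-1}2-1=k(k-3)/2$, and every block has degree $k-2$ or $2(k-3)$.

Since $k\ge4$, all classes have maximum degree. By König's theorem, the multigraph decomposes into matchings that each cover all classes. Each matching specifies an inner block, which meets every covering block in at most one slot. Two inner blocks can share only slots from the block on the triangle, so they share at most one.

For (c) in (D), use the same pattern of slots and ignore their classes. ∎

We will partition edges into groups by means of *lists*.

In (T), $L$ has equally many edges between any two classes. Make one list of these edges for each pair of classes. The $i$th entries of the lists form a group of type (b).

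In (D), admissibility gives $k\mid nv$, and hence $k\mid n(n-1)$. Thus $k\mid 2e(L)$, so $k\mid r\,e(L)$. Moreover, $e(L)=0$ or $e(L)\ge k$. Indeed, all degrees of $L$ are congruent to $n-1$ modulo $k-1$, so either $L$ has no isolated vertex or all its nonzero degrees are at least $k-1$. Any single list of the edges of $L$ can therefore be cut into consecutive groups of type (a), all but the last having size $k$.

Both procedures still work after some edge-disjoint groups of type (c) have been removed, provided that at least $k$ edges remain. In (D), this uses $k\mid r\binom k2$.

### 3.4 The template

Suppose that the edges of $L$ have been partitioned into groups as in Lemma 8, and choose a gadget on each group. Let $\nu(x)$ be the number of triangles in these groups that contain the old point $x$. Let $D$ be the degree of the regular graph $K[X]$.

In a decomposition of $K$, every point lies in $D+\tau$ blocks. The point $x$ lies in $(D-d_L(x))/(k-1)$ given blocks and in $d_L(x)-\nu(x)$ covering blocks. The number of further blocks it needs is therefore the nonnegative integer

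$$\sigma(x)=\tau+\frac{k-2}{k-1}\bigl(D-d_L(x)\bigr)+\nu(x). \tag{4}$$

Create $\sigma(x)$ spokes at $x$, each consisting of $x$ and $k-1$ slots. These spokes and the gadgets are the *pieces* of the *template*. Different pieces have disjoint sets of slots, and each old point lies in $O(n)$ pieces. A *template edge* is a pair that lies in a block of a piece and contains at least one slot.

An edge between an old point $x$ and a slot or new point of class $j$ has *kind* $(x,j)$. An edge between slots or new points of classes $i$ and $j$ has *kind* $\{i,j\}$.

**Lemma 9.** *The template and $G_0-L$ have the same number of edges of each kind.*

*Proof.* The $D+\tau$ given blocks and template blocks through $x$ contain each $K[X]$-neighbour of $x$ exactly once. In (D), they therefore contain $n(k-1)-(n-1)=m$ slots. In (T), they contain $v-n=m$ slots of each class other than that of $x$. This settles the kinds $(x,j)$.

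The equations (2) hold at every new point of $G_0$, and by (3) they hold at every slot of the template. Summing them over a class determines the remaining counts from those of the kinds $(x,j)$. ∎

For the next two sections, choose constants
$$1/n\ll\beta\ll p\ll\eta\ll\alpha\ll1/k.$$

## 4. Dense leaves

Suppose that $e(L)>\alpha^3n^2$.

**Step 1: creating slack at every old point.** Choose edge-disjoint triangles of $L$ one at a time, letting $\nu(x)$ count those chosen so far through $x$. While some $x$ satisfies $D-d_L(x)+\nu(x)<\eta n$, choose another triangle through $x$. This process has $O(\eta n^2)$ steps.

Each step is possible. Fewer than $2\eta n$ of the $K[X]$-neighbours of $x$ fail to be joined to $x$ by an unused edge of $L$. The $K[X]$-neighbourhood of $x$ spans at least $\alpha^3n^2/k^2$ edges of $L$. Only $O(\eta n^2)$ of these are used or meet one of the exceptional neighbours, and any other gives a suitable triangle.

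There are enough unused edges to extend all the triangles to edge-disjoint groups of type (c). Group the remaining edges using arbitrary lists, and form the template. By (4), $\sigma(x)\ge\eta n/2$ for every $x$.

**Step 2: a fractional placement.** At each old point, discard $\lfloor pm/(k-1)\rfloor$ spokes in (D), or $\lfloor pm\rfloor$ spokes in (T). This removes $pm+O(1)$ template edges of each kind $(x,j)$. It also removes $(p+o(1))m^2/2$ edges between slots in (D), or $(p+o(1))m^2$ edges of each kind $\{i,j\}$ in (T). By Lemma 9, the number of remaining template edges of each kind is $1-p+o(1)$ times the corresponding number in $G_0-L$.

A *placement* of a piece $T$ is a class-preserving injection of its slots into $Y$ that sends its template edges to edges of $G_0$, with old points fixed. The graph $G_0-L$ differs from $\Gamma(X)$ only by a graph of bounded degree inside $Y$. So a piece with $z$ slots has $(1+o(1))m^z$ placements. Give each of them weight $m^{-z}$.

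Form a weighted multi-hypergraph whose vertices are the remaining pieces and the edges of $G_0-L$. Each placement gives a hyperedge, consisting of its piece and the images of its template edges.

Every piece has weighted degree $1+o(1)$. Suppose that $f$ is one of $N$ edges of its kind in $G_0-L$. The placements sending a given template edge of that kind to $f$ have total weight $(1+o(1))/N$. Hence $f$ has weighted degree $1-p+o(1)$.

All weighted codegrees are $O(1/n)$. For a piece and an edge, this holds because the edge fixes the image of a slot. For distinct edges $f,f'$, let $u$ be the number of new points in $f\cup f'$. Each piece contributes $O(n^{-u})$, and there are three cases.

* If $u=1$, then $f=xy$ and $f'=x'y$. Only the gadget covering $xx'$ can contribute.
* If $u=2$, then $f\cup f'$ contains an old point, so $O(n)$ pieces contribute.
* If $u\ge3$, we use that there are $O(n^2)$ pieces in all.

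**Step 3: reserving edges.** Put each edge of $G_0-L$ into a graph $R$ independently with probability $p$. By Chernoff's bound, $R$ is $(p,\beta)$-typical with high probability.

Delete from the hypergraph all vertices in $R$ and all hyperedges containing them. Multiply the weight of each surviving placement of $T$ by $(1-p)^{-e(T)}$, where $e(T)$ counts the template edges of $T$. Each vertex $w$, conditional on its survival, now has expected weighted degree $1+o(1)$.

Changing whether another edge $f$ lies in $R$ changes this degree by $O(c_f)$, where $c_f$ is the original weighted codegree of $w$ and $f$. Since $\max c_f=O(1/n)$ and $\sum c_f=O(1)$, we have $\sum c_f^2=O(1/n)$. By the bounded differences inequality, a deviation of $n^{-1/3}$ has probability $\exp(-\Omega(n^{1/3}))$. We may therefore fix a $(p,\beta)$-typical $R$ for which all weighted degrees are $1+o(1)$. The weighted codegrees remain $O(1/n)$.

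**Step 4: completing the decomposition.** Apply Lemma 5 to the sets of surviving edges at each point and the sets of pieces at each old point. This gives edge-disjoint placements in $G_0-L-R$ such that every old point lies in $o(n)$ unplaced gadgets, and every point lies in $o(n)$ uncovered edges of $G_0-L-R$.

Make each unplaced gadget a task, rooted at its old points. For each uncovered edge $f$ of $G_0-L-R$, take as a further task a spoke containing $f$, rooted at the ends of $f$. Complete all these tasks in $R$ by Lemma 6.

All edges outside $R$ are now covered, and the uncovered graph is $(p,O(\sqrt\beta))$-typical. It is residual and balanced, since it was obtained from $G_0$ by deleting spokes and whole gadgets. Lemma 7 completes the decomposition.

## 5. Sparse leaves

Now suppose that $e(L)\le\alpha^3n^2$. Let
$$W=\{x\in X:d_L(x)\ge\alpha n\},\qquad\text{so that}\qquad |W|\le2\alpha^2n.$$
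We first cover all edges between $W$ and $Y$, using an exchange argument in the style of Sauer and Spencer [22].

Order $W$. The *owner* of an edge of $L$ that meets $W$ is its first end in $W$. Sort each list of Section 3.3 by owner, with unowned edges last. Form the corresponding groups and template, using no triangles.

In any list, a point $w\in W$ owns either no edges or an interval of between $\alpha n/(2k)$ and $n$ edges. In (T), this uses that $w$ has equally many $L$-neighbours in all other classes. The groups containing an edge owned by $w$ occupy $O(1)$ intervals of length $O(n)$ in each list. Hence:

$$\text{the groups containing an edge owned by $w$ involve $O(1/\alpha)$ owners in total.}\tag{5}$$

Let $Z_w$ consist of the slots of the spokes at $w$ and of the covering blocks on edges owned by $w$. Regard old points as already placed, at themselves. Call a template edge *placed* if both its ends are placed.

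**Lemma 10.** *There is a class-preserving map $\phi:\bigcup_{w\in W}Z_w\to Y$, injective on each $Z_w$ and within each piece, that sends the placed template edges to distinct edges of $G_0$.*

*Proof.* We treat the points of $W$ in order. Suppose that $\phi$ has the stated properties on the sets preceding $Z_w$.

Consider a class to which $w$ is joined in $K$. By Lemma 9, $w$ has $m$ template neighbours in this class. At most $r|W|$ of them are already placed, at distinct points. The rest, at least $n$ in number, lie in $Z_w$. We can therefore extend $\phi$ by a class-preserving bijection from $Z_w$ to the new points whose edges to $w$ are still unused. We consider only extensions of this form. For each of them, the template edges at $w$ go to distinct edges of $G_0$.

Fix such an extension. Let $U$ be the graph consisting of the edges of $K[Y]-G_0$ and the images of those placed template edges that avoid $w$ and all earlier points of $W$. Loops are ignored. Each new point is the image of at most $|W|$ slots. Each old point other than $w$ and its predecessors has at most $r|W|$ placed template neighbours. So $U$ has maximum degree $O(|W|)$.

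For $z\in Z_w$, let $A(z)$ consist of the images of the other placed slots in its piece, together with the old neighbour of $z$ other than $w$, if there is one. Then $|A(z)|=O(1)$.

Each point belongs to $A(z)$ for only $O(1/\alpha)$ slots $z\in Z_w$. For an old point $x$, such slots lie in the covering block on $wx$. A new point is the image of at most one slot for each owner, so by (5) it is the image of $O(1/\alpha)$ slots in pieces that meet $Z_w$.

Say that a point is *near* a set if it lies in that set or has a $U$-neighbour in it. Call $z'\in Z_w\setminus\{z\}$ a *partner* of $z$ if it has the same class as $z$ and
$$\phi(z')\text{ is not near }A(z),\qquad \phi(z)\text{ is not near }A(z').$$
The first displayed condition excludes $O(|W|)$ slots $z'$, and the second excludes $O(|W|/\alpha)=O(\alpha n)$. So every $z\in Z_w$ has a partner. A partner lies in a different piece, and hence exchanging the images of $z$ and $z'$ changes neither $A(z)$ nor $A(z')$.

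A *collision* is a pair of slots in one piece with the same image. Every collision involves some $z\in Z_w$. Exchanging the images of $z$ and a partner removes all collisions involving these two slots and creates none. Thus some extension has no collisions.

Call a placed template edge *bad* if its image is not in $G_0$ or is also the image of another template edge. Among extensions without collisions, choose one with the fewest bad edges. If there is a bad edge, then some bad edge has an end $z\in Z_w$. Let $z'$ be a partner of $z$, write $y=\phi(z)$ and $y'=\phi(z')$, and exchange these images. No collision arises.

Apart from $wz$ and $wz'$, the placed edges at $z$ and $z'$ now have images $y'a$ with $a\in A(z)$, and $ya'$ with $a'\in A(z')$. These images lie outside $U$ and avoid $w$ and its predecessors. So they belong to $G_0$ and differ from all unchanged images.

They also differ from one another. For two edges at the same slot, this holds because there are no collisions. An equality $y'a=ya'$ would give $y'\in A(z')$, which would mean a collision before the exchange.

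Thus no edge at $z$ or $z'$ is now bad, and no other edge has become bad. This contradicts minimality, so the chosen extension has no bad edges. ∎

By Lemma 9, the map $\phi$ uses every edge of $K$ between $W$ and $Y$. Put $X'=X\setminus W$, and let $R$ consist of the unused edges of $G_0-L$. Then $R\subseteq\Gamma(X')$, and $R$ misses $O(|W|+1)$ edges of $\Gamma(X')$ at each vertex. In particular, $R$ is $(1,\alpha)$-typical.

Discard the spokes at points of $X'$. Turn each incompletely placed gadget into a task by deleting its points in $W$ and taking its other old points and its placed slots as roots. No unplaced slot is adjacent to $W$. A point of $X'$ is a root in fewer than $\alpha n$ tasks, and a new point in at most $|W|$. So Lemma 6, with $1$ and $\alpha$ in place of $p$ and $\beta$, completes all the gadgets.

The uncovered edges form a $(1,O(\sqrt\alpha))$-typical subgraph of $\Gamma(X')$. This graph is residual and balanced, since only spokes and whole gadgets were deleted from $G_0$. Lemma 7 completes the decomposition. This proves Theorems 1 and 2. ∎

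## 6. Arbitrary strength: proof of Theorem 3

For the lower bound, note that admissible orders have bounded gaps. By [16], there is an $S(t,k,n')$ with $n-O(1)\le n'<n$. Add $n-n'$ points that lie in no block. Every embedding of this partial system has a proper subsystem of order $n'$, so (1) gives the claim.

For the upper bound, put $r=k-t$ and $\delta=\min\{\varepsilon,1\}/4$, with $\varepsilon$ from Theorem A. By adding points, we may assume that $n$ is maximal subject to $v\ge(r+1)n+n^{1-\delta}$. Let $X$ be the set of old points, $L$ the leave, and $Y$ a set of $m=v-n$ new points. Put
$$\rho=n/m,\qquad\theta=1-r\rho=\Theta(n^{-\delta}).$$
Let $G$ consist of $L$ and all $t$-sets that meet $Y$. It is $K_k^t$-divisible, since $v$ is admissible. We construct the weights required by Theorem A.

Give each $k$-set $B$ the weight $f(B\cap X)/M$, where $M=m^r/r!$ and $f$ is defined as follows. Put $f(A)=0$ if $A$ contains a $t$-set outside $L$. Thus all non-cliques have weight zero. For every other $A$ with $|A|>t$, put $f(A)=\theta^2$.

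The remaining sets $A$ are exactly the intersections of edges of $G$ with $X$. For such a set, write $a=|A|$, and let $f_i(A)$ be the mean of $f$ over the $(a+i)$-subsets of $X$ containing $A$. An edge $e$ with $e\cap X=A$ receives total weight $1$ exactly when

$$\sum_{i=0}^r\frac1M\binom{n-a}{i}\binom{m-t+a}{r-i}f_i(A)=1. \tag{6}$$

Since $f_0(A)=f(A)$, these equations define the remaining values of $f$ by downward induction on $|A|$. The coefficient of $f_i(A)$ in (6) is $\binom ri\rho^i+O(1/n)$, and $1/n=O(\theta^2)$.

Write
$$(1+\rho z)^{-r}=\sum_{j\ge0}u_jz^j,\qquad c_j=u_0+\dots+u_j,\qquad c_{-1}=0.$$
Among the $t$-subsets of $X$ containing $A$, let $d(A)$ be the proportion that lie in $L$. We claim that, whenever $|A|=t-j$ with $0\le j\le t$,

$$f(A)=c_{j-1}+u_j\,d(A)+O(\theta^2). \tag{7}$$

For $j=0$, this follows from (6) if $A\in L$, and from the definition of $f$ otherwise. Let $j\ge1$. The terms of (6) with $i>j$ are $O(\theta^2)$. For $1\le i\le j$, the mean of $d$ over the $(a+i)$-sets containing $A$ is $d(A)$, so induction gives
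$$f_i(A)=c_{j-i-1}+u_{j-i}\,d(A)+O(\theta^2).$$
On the other hand,
$$\sum_{i=0}^{\min\{j,r\}}\binom ri\rho^i\bigl(c_{j-i-1}+u_{j-i}\,d(A)\bigr)=[z^j]\left(\frac z{1-z}+d(A)\right)=1.$$
Comparing this identity with (6) proves (7).

The numbers $u_j$ alternate in sign, and
$$|u_{j+1}/u_j|=\rho\,\frac{r+j}{j+1}\le r\rho<1.$$
Hence $\theta=c_1\le c_j\le c_0=1$ for all $j\ge0$. For $j\ge1$, the main term of (7) is $(1-d(A))c_{j-1}+d(A)c_j$, which lies in $[\theta,1]$. For $A\in L$, it equals $1$.

Every $k$-clique of $G$ therefore has weight between $\theta^2/M$ and $2/M$. Since $M=\Theta(v^r)$, Theorem A applies with $\omega=\theta^3$. ∎

## 7. Quadruple systems: proof of Theorem 4

The admissible orders are those congruent to $2$ or $4$ modulo $6$. By Theorem 3, we may assume that $n$ is large and $v=2n+2\tau$, where $\tau$ is a nonnegative integer and $\tau=o(n)$. Let $X$ be the point set of the given system, and let $Y=\mathbb Z_m$ with $m=n+2\tau$. Both $n$ and $m$ are even.

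A $3$-graph is *linear* if any two of its triples share at most one point.

**Lemma 11.** *There are edge-disjoint, linear, $\tau$-regular $3$-graphs $F_x$ on $Y$, one for each $x\in X$, such that the number $\lambda(yy')$ of triples of $\bigcup F_x$ containing any pair $yy'$ is even and $o(n)$.*

*Proof.* We may assume $\tau\ge1$. For distinct positive integers $a,b<m/4$, put
$$C(a,b)=\bigl\{\{y,y+a,y+a+b\}:y\in\mathbb Z_m\bigr\}.$$
Different ordered pairs $(a,b)$ give disjoint families. Each family is linear and $3$-regular. Both $C(a,b)$ and $C(b,a)$ cover exactly the pairs with difference $\pm a$, $\pm b$ or $\pm(a+b)$. If $3\mid m$ and $a\equiv b\equiv1\pmod3$, then each of them splits into three perfect matchings according to the residue of $y$ modulo $3$.

Write $\tau=3q+\tau'$ with $\tau'\in\{0,1,2\}$. We build the $F_x$ by serving *requests*, each with its own pair $(a,b)$. Partition $X$ into pairs and make $q$ requests for each pair. To serve such a request, give $C(a,b)$ to one of its points and $C(b,a)$ to the other.

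If $\tau'\ne0$, each point also needs $\tau'$ perfect matchings. Since $3$ divides neither $n$ nor $n+\tau$, we then have $\tau\equiv n\pmod3$. Hence $6\mid m$ and $n\tau'\equiv4\pmod6$. List the points of $X$ in a fixed order, repeated $\tau'$ times.

Partition $Y$ into intervals of length six, and place an octahedron on each. The eight faces of an octahedron form four complementary pairs. We thus obtain four perfect matchings of $Y$ that together cover each pair zero or two times and use only differences at most $5$. Give these to the first four entries of the list. Cut the remaining entries into consecutive runs of six. Each run is a request involving six distinct points, to be served by the six perfect matchings in $C(a,b)\cup C(b,a)$.

There are at most $\tau n$ requests. For each in turn, choose an unused pair $(a,b)$ with $6\le a<b<m/4$ and $a\equiv b\equiv1\pmod3$. Require that none of $a,b,a+b$ has been used as a difference by an earlier request sharing a point with this one, or by more than $\sqrt{\tau n}$ earlier requests.

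This forbids $O(\tau+\sqrt{\tau n})=o(n)$ differences. So only $o(n^2)$ of the $\Theta(n^2)$ candidate pairs are excluded, and a choice always exists. The resulting $F_x$ have all the required properties. ∎

Take the blocks $\{x\}\cup T$ for $x\in X$ and $T\in F_x$. No two share a triple. Let $G$ consist of the uncovered triples that meet both $X$ and $Y$, and let $H$ be the complete $3$-graph with two vertices in each part.

Each pair $xy$ with $x\in X$ and $y\in Y$ lies in $m-1-2\tau=n-1$ edges of $G$ with two new points. Listing edges with two old points first, the degree vectors are therefore as follows.

| Set | In $H$ | In $G$ |
|---|---|---|
| $\emptyset$ | $(2,2)$ | $\left(m\binom n2,\ m\binom n2\right)$ |
| $x$ | $(2,1)$ | $\left(m(n-1),\ m(n-1)/2\right)$ |
| $y$ | $(1,2)$ | $\left(\binom n2,\ n(n-1)\right)$ |
| $xx'$ | $(2,0)$ | $(m,\ 0)$ |
| $xy$ | $(1,1)$ | $(n-1,\ n-1)$ |
| $yy'$ | $(0,2)$ | $(0,\ n-\lambda(yy'))$ |

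Since $m$, $n$ and $\lambda(yy')$ are even, $G$ is $H$-divisible. It is also $(1,o(1))$-typical, so Theorem B decomposes it into blocks.

The triples still uncovered all lie in $Y$. They form a $K_4^3$-divisible $3$-graph, because they remain after deleting edge-disjoint blocks from $K_v^3$. This $3$-graph is $(1,o(1))$-typical on $Y$ by Lemma 11. A second application of Theorem B, with a single part, completes the embedding. ∎

## 8. What remains open

The constants $v_0$ come from Keevash's theorems and are very large, so our results do not settle small orders.

For $t\ge3$, we have determined the threshold for partial systems only up to the error term $n^{1-\delta}$. Even for large complete systems, (1) and admissibility are not always sufficient. If $t=3$ and equality holds in (1), then every block containing both an old and a new point contains exactly two old points. The blocks through two fixed new points then partition the old points into pairs, so $n$ must be even. For $k=5$, this excludes all the admissible pairs $n\equiv17\pmod{60}$, $v=3n-1$. It is natural to ask whether the error term in Theorem 3 can always be replaced by a constant.
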